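\documentclass[11pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\cA}{\mathcal{A}}

\title{Dynamic Edge Orientation in Logarithmic Worst-Case Time\\
with $\mathrm{poly}(\log\log\log n)$ Reorientations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An $n$-vertex graph of arboricity at most $\alpha$ can be oriented so that no out-degree exceeds $\alpha$. We study the cost of keeping the out-degrees at $O(\alpha)$ while edges are inserted and deleted.

The amortized cost is now known to be below every fixed iterated logarithm of $n$. In the worst case, the best published bounds at out-degree $O(\alpha)$ are about $\log^2 n$, both for the update time and for the number of reoriented edges. Whether logarithmic worst-case time is possible has been open since the work of Brodal and Fagerberg (1999).

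We give a deterministic algorithm with out-degree $O(\alpha)$ that reorients $(\log\log\log n)^{O(1)}$ edges in every update. Its worst-case update time is $O(\log n)$ when $\alpha$ is at most polylogarithmic, and $O(\alpha+\log n)$ for every $\alpha$.
\end{abstract}

\section{Introduction}

Orienting a graph assigns each edge to one of its endpoints, which we call the \emph{owner} of the edge. If every vertex owns few edges, then each vertex can store, scan and update its own edges cheaply, however large its degree is. For this reason orientations of low out-degree underlie many data structures for sparse graphs.

\paragraph{Dynamic Graphs.}
We consider a simple graph on $n$ fixed vertices that starts empty and changes by one edge insertion or deletion at a time. An algorithm is measured by its maximum out-degree, its update time, and the number of edges that it reorients, or \emph{flips}, in an update. The last measure matters in its own right, since any structure built on the orientation has to react to every flip. All our bounds are deterministic and hold for every single update.

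\paragraph{Arboricity.}
A graph has arboricity at most $\alpha$ if every nonempty vertex set $U$ spans at most $\alpha(|U|-1)$ edges. Such a graph is a union of $\alpha$ forests~\cite{NW64}, and so has an orientation of out-degree at most $\alpha$. We assume that a known $\alpha\le n$ bounds the arboricity at all times.

\subsection{Main Result}

Theorem~\ref{thm:main} gives an algorithm that maintains an explicit orientation with
\begin{itemize}[noitemsep]
\item maximum out-degree $O(\alpha)$,
\item $(\log\log\log n)^{O(1)}$ flips per update, for every $\alpha$, and
\item update time $O(\log n)$ if $\alpha\le(\log n)^{O(1)}$, and $O(\alpha+\log n)$ in general.
\end{itemize}
In particular, graphs of constant arboricity admit constant out-degree with $O(\log n)$ worst-case update time. This answers a question of Brodal and Fagerberg~\cite{BF99}, recently restated as~\cite[Question~1.1]{DNS26}. For $\alpha\ge\log n$, the algorithm of~\cite{BB20} already has out-degree $O(\alpha)$ and update time $O(\log n)$, so this pair of bounds is now available for all $\alpha$. The constants in our bounds, including the exponent, are very large.

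\subsection{Comparison with Previous Work}

Brodal and Fagerberg~\cite{BF99} obtained out-degree $O(\alpha)$ in $O(\alpha+\log n)$ amortized time. Hiken and Wein~\cite{HW26} lowered the amortized number of flips to $O(\alpha\log\log n)$. Dhulipala~\cite{Dhu26} lowered it to $O(\log\log n)$, and Domingues, Erman, Nguyen and Solomon~\cite{DENS26} to $O(\log^{(k)}n)$ for every fixed $k$, where $\log^{(k)}$ is the $k$-fold logarithm. Dhulipala and Gowda~\cite{DG26} proved that constant out-degree requires $\Omega(2^{\log^*n})$ flips per update, even in the amortized sense and on forests.

Worst-case bounds begin with Kopelowitz, Krauthgamer, Porat and Solomon~\cite{KKPS14}, whose main theorem we improve. They obtain out-degree $\Delta=O(\beta\alpha+\log_\beta n)$ for a parameter $\beta>1$, with insertion time $O(\beta\alpha\Delta)$, deletion time $O(\Delta)$ and $\Delta+1$ flips. The table shows their bounds for $\beta=2$, together with later worst-case bounds.

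\begin{center}\small
\begin{tabular}{llll}
\hline
 & Out-degree & Update time & Flips\\
\hline
\cite{KKPS14} & $O(\alpha+\log n)$ & $O(\alpha(\alpha+\log n))$ & $O(\alpha+\log n)$\\
\cite{BB20} & $O(\alpha+\log n)$ & $O(\log n)$ & same as time\\
\cite{DENS26} & $O(\alpha+\log n)$ & $O(\min\{\alpha,\log n\}+\log^{(k)}n)$ & same as time\\
\cite{CCH24} & $O(\alpha)$ & $O(\log^3n\log\alpha)$ & $O(\log^2n\log\alpha)$\\
via \cite{BB20}, see \cite{BBD26} & $O(\alpha)$ & $O(\log^2 n)$ & same as time\\
This paper & $O(\alpha)$ & $O\big((1+\frac{\log\alpha}{\log\log n})^2\log n\big)$ & $(\log\log\log n)^{O(1)}$\\
\hline
\end{tabular}
\end{center}

The algorithm of~\cite{CCH24} and the simpler algorithm of~\cite{KKPS14} adapt to the current arboricity, which ours does not. Randomization gives further results for special classes. Random walks yield constant out-degree in logarithmic time on forests and outerplanar graphs~\cite{DNS26}. On forests without deletions, out-degree $3$ is possible with $O(\log\log n)$ flips per insertion, with high probability~\cite{BKK21}.

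\subsection{Our Techniques}

We use one scheduling device twice. A \emph{ladder} (Section~\ref{sec:ladder}) is a stack of copies of an amortized algorithm, in which a new copy takes over while the copy below it is busy. Work is done only at the top, and the height stays $O(\log n)$.

The first use (Section~\ref{sec:implicit}) gives the time bound. As in~\cite{SW20,CCH24}, each edge is cut into $\Theta(\log n)$ units, which its endpoints share. We show how to process updates in logarithmic amortized time, from an arbitrary starting state, while the maximum load grows by a factor of only $1+O(1/\log n)$. The loss over the whole ladder is then a constant factor. The resulting orientation is implicit and may change drastically in one update, but all its past versions can be queried.

The explicit orientation (Section~\ref{sec:few}) copies the direction of each edge from past versions. A vertex has small out-degree if its edges consult few versions, so the task is to make neighboring edges agree on which versions to consult. A second ladder leaves only $O(\log n)$ versions to choose from, and a dyadic rule, like that of an interval tree, narrows them to $O(\log\log n)$ at each vertex. This reduces the problem to graphs of maximum degree $O(\alpha\log\log n)$. In such graphs, a scheme in the spirit of Bentley and Saxe~\cite{BS80} keeps the timestamps of neighboring edges interleaved, at a cost polylogarithmic in $\log\log n$.

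To turn interleaved timestamps into a common time, we adapt the recursion on interval lengths that Beimel, Nissim and Stemmer~\cite{BNS13} introduced in differential privacy. Our notion of interleaving is the cumulative distance of Cohen et al.~\cite{CLN23}, whose work also inspired the lower bound of~\cite{DG26}.

\subsection{Selected Applications}

\begin{theorem}[Forest decompositions and adjacency labels]
For a fully dynamic graph of constant arboricity, one can deterministically maintain a partition of the edges into $O(1)$ forests, and adjacency labels of $O(\log n)$ bits. Every update takes $O(\log n)$ time and changes $(\log\log\log n)^{O(1)}$ forest assignments and labels.
\end{theorem}

Both parts follow from Theorem~\ref{thm:main} by standard reductions. The label of a vertex consists of its name and those of its out-neighbors. For the forests, give the out-edges of each vertex distinct numbers, and group edges by their number and by whether they point up or down in a fixed vertex order (see~\cite[Section~1.3]{DENS26}).

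\subsection{Preliminaries}

We work on a word RAM with $\Theta(\log n)$-bit words. Logarithms are binary, $n$ is sufficiently large, and
\[
\eta=1+\log\alpha/\log\log n .
\]
Arrays are initialized lazily, in constant time. \emph{Time} is the index of the current update, and $G_t$ is the graph after update $t$. The \emph{name} of an edge is its insertion time, so a reinserted edge counts as a new edge. A search tree finds the name of an edge from its endpoints in $O(\log n)$ time.

We may assume that there are at most $H=4n^2$ updates. Otherwise, start a new copy of the data structure every $n^2$ updates, insert edges into the newest copy, and in each update move one edge to it from the previous copy. At most two copies are nonempty at any time, and each receives at most $H$ updates. All bounds change by a constant factor.

We use three known results. The first follows from Theorem~1.1(a) and Corollary~1.1(a) of~\cite{DENS26}, which analyze the algorithm of~\cite{BF99}.

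\begin{theorem}[\cite{DENS26}]\label{thm:amortized}
There is a deterministic algorithm $\cA$ that maintains out-degree at most $\delta=O(\alpha)$. Starting from the empty graph, it handles any $k$ updates with $O(k\log^{(3)}n)$ time and flips in total, if deleted edges are given by pointers.
\end{theorem}

\begin{theorem}[\cite{AT07}]\label{thm:pred}
A set of $O(\log n)$-bit integers can be maintained deterministically under insertions and predecessor searches in $O((\log\log n)^2)$ worst-case time per operation.
\end{theorem}

\begin{theorem}[\cite{PT14}]\label{thm:rank}
A set of $O(\alpha)$ words can be maintained deterministically under insertions, deletions and rank queries in $O(\eta)$ worst-case time per operation.
\end{theorem}

\section{Ladders for Bounding the Worst-Case Work}\label{sec:ladder}

A \emph{ladder} is a stack of \emph{levels} $0,\dots,h$. Each level runs a dynamic algorithm that can be suspended between steps. Level $\lambda$ has an opening time $o_\lambda$ and a position $p_\lambda$, which is the last update it has finished. It also holds a set of \emph{items}, whose meaning depends on the application. Initially $h=o_0=p_0=0$ and there are no items. Algorithm~\ref{alg:ladder} handles update $t$, for integer parameters $\sigma,F\ge1$ and $B=2F$. Each iteration of its loop is called a \emph{move}.

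\begin{algorithm}[h]
\caption{{\sf Ladder-Update}$(t)$}\label{alg:ladder}
\begin{algorithmic}[1]
\STATE \emph{push:} increase $h$, and open level $h$ with $o_h=p_h=t$
\FOR{$8\sigma B^4$ iterations, stopping early if $h=0$}
\IF{$p_{h-1}<t$}
\STATE \emph{advance:} level $h-1$ executes one step of update $p_{h-1}+1$
\ELSIF{level $h$ holds an item}
\STATE \emph{remove} one such item
\ELSE
\STATE \emph{pop:} discard level $h$, and decrease $h$
\ENDIF
\ENDFOR
\end{algorithmic}
\end{algorithm}

The top level always has position $t$, and level $\lambda$ advances only while $\lambda+1$ is the top level. Hence, whenever the levels involved exist,
\begin{equation}\label{eq:positions}
p_\lambda\le p_{\lambda+1}
\qquad\text{and}\qquad
o_{\lambda+1}-1\le p_\lambda<o_{\lambda+2}.
\end{equation}
An application may delete items at any moment, but it must satisfy three conditions.
\begin{enumerate}[label=(L\arabic*),noitemsep]
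\item For every $k$, a level spends at most $\sigma k$ steps on the first $k$ updates after its opening time.
\item A push creates at most $\sigma F$ items, and a move creates at most $F$ items.
\item A removal creates items only on levels below $h$, and a pop creates none.
\end{enumerate}

\begin{lemma}\label{lem:ladder}
Under these conditions, $h$ never exceeds $L=\lceil\log(H+1)\rceil+3$.
\end{lemma}

\begin{proof}
Let $q_\lambda\in\{p_\lambda,p_\lambda+1\}$ be the last update that level $\lambda$ has begun, and put $q_{-1}=0$. These numbers are nondecreasing in $\lambda$. Let $c_\lambda$ be $\sigma(q_\lambda-o_\lambda)$ minus the number of advances of level $\lambda$, so that $c_\lambda\ge0$ by (L1). Let $N_\lambda$ be the number of items on level $\lambda$. Define
\[
\Phi=\sum_{\lambda=0}^h B^\lambda\Big(N_\lambda+B^2c_\lambda+\sigma B^2(q_\lambda-q_{\lambda-1})+2\sigma B^3\Big).
\]
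When level $h-1$ begins an update, $\Phi$ changes by $\sigma B^2(2B^{h-1}-B^h)\le0$. Apart from this, an advance changes $\Phi$ by at most $-B^{h+1}+FB^h$, a removal by at most $-B^h+FB^{h-1}$, and a pop by at most $-2\sigma B^{h+3}$. So every move at height $h$ lowers $\Phi$ by at least $B^h/2$.

Consider an update that starts at height $h$. Its push raises $\Phi$ by at most $2\sigma B^{h+3}+2\sigma B^{h+4}$. Suppose that $h\ge1$. If levels $h+1$ and $h$ are both popped, these two pops cancel the increase. Otherwise all $8\sigma B^4$ moves are made, each at height at least $h$, and they cancel it. Thus $\Phi$ grows only in updates that start at height $0$, and then by at most $4\sigma B^4$.

After update $t$ we therefore have $2\sigma B^{h+3}\le\Phi\le4\sigma B^4(t+1)$, which gives $h\le\log(t+1)+2$. The next push adds one level.
\end{proof}

\section{Worst-case Algorithm for an Implicit Orientation}\label{sec:implicit}

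Put
\[
w=100(\alpha+\delta),\qquad m=\big\lceil\sqrt{42(L+1)}\,\big\rceil,\qquad b=m^2=\Theta(\log n).
\]
Every edge consists of $b$ \emph{units}, each held by one of its endpoints. The \emph{load} of a vertex is the number of units that it holds. The owner of an edge is the endpoint that holds more of its units, with ties broken by vertex name.

The \emph{state} stores the division of each edge and the load of each vertex. For each vertex it also stores a list of the edges of which it holds some unit, and the set of edges that it owns, using Theorem~\ref{thm:rank}.

\subsection{Insertions and Deletions}

A \emph{run} has a parameter $\Lambda$ with $wb\le\Lambda\le2wb$, and it starts from any state whose loads are at most $\Lambda$. It keeps a private counter $n_v$ for each vertex $v$, initially zero. A deletion removes the edge and its units. Insertions are handled by Algorithm~\ref{alg:insert}, and an iteration of its outer loop is called a \emph{shed} of $v$ of size $c$.

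\begin{algorithm}[h]
\caption{{\sf Insert}$(e)$}\label{alg:insert}
\begin{algorithmic}[1]
\STATE give all $b$ units of $e$ to one endpoint
\WHILE{some vertex $v$ has load greater than $\Lambda+42w$}
\STATE $n_v\leftarrow n_v+1$, \ $c\leftarrow\min\{n_v,m\}$, \ $x\leftarrow wc$
\FOR{each edge $f$ in the list of $v$, until $x=0$}
\STATE $y\leftarrow\min\{c,\ x,\ \text{number of units of $f$ held by $v$}\}$
\STATE transfer $y$ units of $f$ to its other endpoint, and set $x\leftarrow x-y$
\ENDFOR
\ENDWHILE
\STATE update the sets of owned edges, with deletions before insertions
\end{algorithmic}
\end{algorithm}

A shed always transfers exactly $wc$ units. Indeed, each edge can carry at least a $c/b$ fraction of the units that $v$ holds on it, and the load of $v$ exceeds $wb$.

\paragraph{Correctness and Runtime Analysis}

\begin{lemma}\label{lem:run}
A run completes its first $k$ updates in $O(kb\eta)$ time, for every $k\ge1$. After each of them, all loads are at most $\Lambda+42w$.
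\end{lemma}

\begin{proof}
Only the time bound needs proof. Stop the run after any shed that belongs to its first $k$ updates. Let
\[
r_v=\min\{n_v,m\},\qquad S=\{v:r_v\ge1\},\qquad X=\sum_vr_v .
\]
We bound $X$, then the number of sheds, and then the number of transfers.

\emph{Step 1: $wX=O(kb)$.}
Let $\mathrm{out}(v)$ and $\mathrm{in}(v)$ count the units that $v$ has sent and received in sheds, and let $\mathrm{new}(v)$ count those it has received in line~1. A vertex $v\in S$ started with load at most $\Lambda$. Just after its last shed, its load exceeded $\Lambda+42w-wr_v$. Since deletions only lower loads,
\begin{equation}\label{eq:balance}
\mathrm{out}(v)-\mathrm{in}(v)\le\mathrm{new}(v)+wr_v-42w\qquad(v\in S).
\end{equation}
Multiply~\eqref{eq:balance} by $1-1/(r_v+1)$ and sum over $S$. This factor lies in $[1/2,1]$ on $S$ and vanishes outside $S$, so
\begin{equation}\label{eq:test}
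\sum_{\text{units sent from $u$ to $v$}}\Big(\frac1{r_v+1}-\frac1{r_u+1}\Big)\le kb+wX-21w|S| .
\end{equation}
Call a unit sent by $u$ \emph{early} if it is sent in one of the first $r_u$ sheds of $u$. Other units are sent only when $r_u=m$, so their terms are nonnegative. Vertex $u$ sends $wr_u(r_u+1)/2$ early units, at most $r_u(r_u+1)/2$ of them on any one edge.

Call an edge $uv$ \emph{flat} for $u$ if $7(r_v+1)>r_u+1$. A unit sent by $u$ contributes at least $-1/(r_u+1)$ on a flat edge, and at least $6/(r_u+1)$ on any other edge. So the early units of $u$ contribute at least $3wr_u$, less a loss of $7/(r_u+1)$ for each early unit sent on a flat edge.

If $r_u\le6$, the total loss of $u$ is at most $7wr_u/2\le21w$. If $r_u\ge7$, a flat edge has $r_v\ge1$ and $r_u\le13r_v$, so the loss on it is at most $7r_u/2\le46\min\{r_u,r_v\}$. The initial graph has an orientation of out-degree at most $\alpha$, and at most $k$ edges have been inserted. Therefore the sum of $\min\{r_u,r_v\}$ over all edges seen by the run is at most $\alpha X+km$. Counting each edge for both endpoints, the left side of~\eqref{eq:test} is at least
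\[
3wX-21w|S|-92(\alpha X+km).
\]
Since $w\ge100\alpha$, it follows that $wX\le kb+92km=O(kb)$.

\emph{Step 2: $w\sum_vn_v=O(kb)$.}
We use the comparison argument of~\cite{BF99}. Orient the initial edges once and for all with out-degree at most $\alpha$, and orient the inserted edges as $\cA$ would. This comparison orientation has out-degree at most $w/100$ and makes $O(km)$ flips. Call a unit \emph{misplaced} if it is held by the head of its edge in the comparison orientation. A shed of size $c$ sends at most $wc/100$ units that were not misplaced. Hence it lowers the number of misplaced units by at least $wc/2$.

On inserted edges, misplaced units otherwise arise only from insertions and comparison flips, so the net decrease due to sheds is $O(kbm)$. On the initial edges with head $v$, the net decrease is at most $\min\{\Lambda,\mathrm{out}(v)\}$. This is at most $2wmr_v$: use the second term if $n_v\le m$, and the first otherwise. By Step~1, the sheds send $O(mwX+kbm)=O(kbm)$ units in total. Every shed of a vertex after its $m$-th sends $wm$ units. Thus $w\sum_v(n_v-r_v)=O(kb)$, and Step~1 gives the claim.

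\emph{Step 3: there are $O(kb)$ transfers.}
Call a transfer \emph{short} if its sender held fewer than $c$ units of the edge and sent them all. A shed has at most $w+1$ other transfers, so Step~2 bounds those by $O(kb)$. After a short transfer, one endpoint holds all $b$ units, and the next transfer on that edge is not short. It therefore remains to count the distinct edges that are used.

At most $\alpha|S|+k$ of them have both endpoints in $S$. Each of the others carries at least one unit out of $S$, and no unit is sent back. By~\eqref{eq:balance}, at most $kb+wX$ units leave $S$. Both counts are $O(kb)$.

These bounds hold wherever we stop, so the loop terminates. Overloaded vertices are kept in a queue. Each transfer takes constant time and changes at most one owner, which costs $O(\eta)$ in the last line.
\end{proof}

\subsection{Runs on a Ladder}

Each level $\lambda$ of a ladder has a state and a run with parameter $\Lambda_\lambda=wb+42w\lambda$. Level $0$ starts from the empty graph. We add two rules.
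\begin{itemize}[noitemsep]
\item A pushed level starts a run from a copy of the state below it, and processes update $t$ at once.
\item When an advance makes $p_{h-1}=t$, level $h$ is \emph{restarted}. Its run ends, and it starts a new run from a copy of the state of level $h-1$.
\end{itemize}
States are copied only from levels that have just finished an update. By induction and Lemma~\ref{lem:run}, every run on level $\lambda$ starts with loads at most $\Lambda_\lambda$, and has loads at most $\Lambda_{\lambda+1}$ after each update. Also $\Lambda_{L+1}\le2wb$ by the choice of $b$. Condition (L1) holds with $\sigma=O(b\eta)$, by summing Lemma~\ref{lem:run} over the runs of a level.

\paragraph{Sharing memory.}
The copies are not made physically. An item on level $\lambda$ records a value for one memory cell of the state. It points to the run that was current on level $\lambda$ when the item was created, and it is \emph{void} once that run has ended. On level $\lambda$, the value of a cell is that of its highest non-void item on a level at most $\lambda$, or zero if there is none. With this convention, both kinds of copying take constant time.

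The items of a cell form a stack, ordered by level. Every access to the cell first deletes the top item if it is void. Items become void only on the top level, and no item is ever placed above a void one. So only the top item of a cell can be void.

Only levels $h$ and $h-1$ access memory, and they find their values among the top two items. A write creates or changes the item of the writing level. Before level $h-1$ writes to a cell that has no item on level $h$, it creates one with the old value. All this takes constant time per access.

A removal takes place only after level $h$ has been restarted in the current update, so it merely deletes a void item. Thus (L2) and (L3) hold with $F=O(1)$, and an update takes $O(\sigma)=O(\eta\log n)$ time.

\paragraph{Reading the past.}
We keep a log for each cell, as in the fat-node method of~\cite{DSST89}. At the end of an update, for each cell that was accessed or lost an item, we append the time and copies of its top two items. Each run records the time at which it ends.

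Suppose that we want the value of a cell in the top state at the end of update $z$. We find its last log entry with time at most $z$. The stack of the cell did not change between that entry and the end of update $z$. So the answer is the value of the first item, unless its run had ended by time $z$, in which case it is the value of the second. Missing values are zero.

A log is stored in blocks of $\lceil\log n\rceil$ entries. The first times of the blocks are kept in two copies of the structure of Theorem~\ref{thm:pred}. While a block fills up, its first time is inserted into one copy and then into the other, at $O(1)$ steps per append. Thus one copy can always be searched, and the last block is checked directly. An append takes $O(1)$ time and a search takes $O((\log\log n)^2)$ time.

\subsection{Conclusion}

Let $R_z$ be the orientation of $G_z$ given by the owners in the top state at the end of update $z$. All loads are at most $2wb$ and an owner holds at least $b/2$ units. We have proved the following.

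\begin{theorem}\label{thm:implicit}
There is a deterministic algorithm with worst-case update time $O(\eta\log n)$ that defines an orientation $R_z$ of each $G_z$, of out-degree at most $4w=O(\alpha)$. For any $z$ up to the current time, it answers each of the following queries in $O(\eta(\log\log n)^2)$ time:
\begin{itemize}[noitemsep]
\item find the owner in $R_z$ of a given edge of $G_z$;
\item count the edges that a given vertex owns in $R_z$ and whose names lie in a given range.
\end{itemize}
\end{theorem}

\section{An Algorithm with Few Reorientations}\label{sec:few}

Every update is first passed to the algorithm of Theorem~\ref{thm:implicit}. Put $d=4w+2\delta=O(\alpha)$.

\subsection{Pieces and Pinned Lists}

Call the smaller endpoint of an edge its \emph{left} endpoint, and the other its \emph{right} endpoint. A \emph{piece} is a changing subset of the present edges. It has \emph{type} $(D_1,D_2)$ if every vertex is the left endpoint of at most $D_1d$ of its edges, and the right endpoint of at most $D_2d$.

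A \emph{split} of a piece gives each of its edges to one endpoint. The edges given to their left endpoints form the \emph{left child} of the piece, and the others form its \emph{right child}. After each operation of a split, the net changes are passed to the children, with departures before arrivals. A bound on the type of a child that holds between operations therefore holds at all moments. A departure only erases the edge from the split and from the child that contains it.

We shall build a tree of $O(1)$ splits. Its root is the whole graph, of type $(\infty,\infty)$, and each of its leaves has $D_1=O(1)$ or $D_2=O(1)$. Directing the edges of every leaf away from that side gives out-degree $O(d)$.

The splits use the following tool. A \emph{list} holds at most $Dd$ edges, for an integer $D\ge2$. Its user may delete an edge or \emph{reset} it, and an edge is reset when it joins the list. After each reset, the list may \emph{extend} some of its edges. The \emph{interval} of an edge runs from the time of its last reset to the time of its last reset or extension. The list specifies a few times, called \emph{pins}. An edge is \emph{pinned} if its interval contains a pin.

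\begin{lemma}\label{lem:list}
A list can be operated in either of two modes.
\begin{itemize}[noitemsep]
\item \emph{Coarse:} there are $O(\log D)$ extensions per reset and $O(\log D)$ pins. Every edge is pinned, except possibly those of the last $d$ resets.
\item \emph{Fine,} with an integer parameter $K\ge1$: there are at most $DK$ extensions per reset and one pin. Every edge is pinned, except possibly those of the last $\lceil d/K\rceil-1$ resets.
\end{itemize}
\end{lemma}

\begin{proof}
Number the resets $1,\dots,N$. Each pin is the time of a reset, and we describe it by the number of that reset. Keep the edges in a queue, with new edges joining at the back. A \emph{rotation} extends the front edge and moves it to the back. An edge that is present during $Dd$ consecutive rotations is extended by one of them.

In fine mode, make $DK$ rotations per reset, and use the pin $N-\lceil d/K\rceil+1$. An edge whose last reset is not after the pin has been extended at or after the pin.

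In coarse mode, let $g=\lceil\log D\rceil$. At reset $N$, make one rotation. For $i=0,\dots,g$, also extend the edge of reset $N-2^id$, if it is present. The pins are the positive multiples of $2^id$ in $(N-2^{i+1}d,N]$, for $i=0,\dots,g$. There are at most $2g+2$ of them.

Consider an edge whose last reset is $x\le N-d$. If $2^id\le N-x<2^{i+1}d$ with $i\le g$, then it was extended at reset $x+2^id$, and $[x,x+2^id]$ contains a pin. Otherwise $x\le N-2^{g+1}d$. The edge was then extended during the last $2^gd$ resets, so the multiple of $2^gd$ in $(N-2^{g+1}d,N-2^gd]$ pins it.
\end{proof}

A circular array of the last $O(Dd)$ resets implements both modes, in constant time per extension or pin.

\subsection{Splitting Pieces of Unbounded Degree}\label{sec:hubs}

We use a second ladder, whose level $\lambda$ maintains an orientation $Y_\lambda$. Edges inserted by time $o_\lambda$ are oriented as in $R_{o_\lambda}$. Later edges are handled by a private copy of $\cA$, which starts empty at time $o_\lambda$. The level first lets $\cA$ finish an update, and then copies the net changes into $Y_\lambda$, one edge per step.

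So $Y_\lambda$ has out-degree at most $d$ at every moment, and it orients all present edges that were inserted by time $p_\lambda$. Condition (L1) holds with $\sigma=O(\log^{(3)}n)$.

\paragraph{Decisions.}
A split of this subsection assigns an edge $e$ by making a \emph{decision}. The decision has a \emph{base} $\tau$, which is a time between the insertion of $e$ and the current time $t$. Let
\[
x=\min\{\lambda:p_\lambda\ge\tau\},\qquad y=\min\{\lambda:p_\lambda\ge t\}.
\]
The \emph{label} of the decision is the integer $\lambda\in[x,y]$ divisible by the highest power of two, and is $0$ if $x=0$. The edge is given to its owner in $Y_\lambda$, which is defined because $p_\lambda\ge\tau$.

The decision \emph{stands} until it is replaced or $e$ leaves the piece. While it stands, it is an item on level $\lambda$. To \emph{renew} a decision is to replace it by a new one with the same base.

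When the ladder removes an item, we renew that decision. When $Y_\lambda$ flips an edge, we renew the decisions about that edge that have label $\lambda$, treating descendant splits before their ancestors. Hence standing decisions always agree with the orientations named by their labels. During a removal we have $y=h-1$, so (L3) holds. We verify (L2) at the end of this subsection, by a count that does not depend on the height.

\begin{lemma}\label{lem:span}
Let $Q=\lceil4\log L+6\rceil d$. Fix a split, a vertex $v$ and a time $\theta$. At most $Q$ edges are given to $v$ by standing decisions that have base at most $\theta$ and were made at time $\theta$ or later.
\end{lemma}

\begin{proof}
Write $\lev(\tau)=\max\{\lambda:o_\lambda\le\tau\}$, evaluated in the current ladder. By~\eqref{eq:positions}, a decision made at time $t'$ with base $\tau$ initially satisfies
\[
x\le\lev(\tau),\qquad y\ge\lev(t')-1 .
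\]
These inequalities persist while the decision stands. A later push changes neither value of $\lev$. A pop of level $h$ can only lower a value from $h$ to $h-1$. At that moment the label is at most $h-1$, and hence so is $x$.

If $\tau\le\theta\le t'$, then $[x,y]$ therefore contains some $c\in\{\lev(\theta)-1,\lev(\theta)\}$. Consider a nonzero label, and let $2^j$ be the highest power of two that divides it. The label is the only multiple of $2^j$ in $[x,y]$, so it is the nearest such multiple to $c$ from above or from below. This leaves at most $4(\log L+1)+1$ possible labels. Each of the corresponding orientations gives at most $d$ edges to $v$.
\end{proof}

\paragraph{Hubs.}
On a side of unbounded degree, each vertex acts as a \emph{hub}. It keeps the edges given to it in a first-in first-out queue. From time to time it receives a \emph{notice} about an incident edge. It then takes the two oldest edges from its queue, or all of them if there are fewer, and renews their decisions. Notices are handled one at a time.

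Our splits obey the following rule: a hub receives a notice about each incident edge before the first decision on it, and the base of a decision is never later than the latest such notice.

\begin{lemma}\label{lem:hub}
The queue of a hub never holds more than $2Q+1$ edges.
\end{lemma}

\begin{proof}
Consider a moment at which an edge joins the queue, and assume that the bound has held so far. If the hub has received at most $Q+1$ notices, it has at most $Q+1$ edges. Otherwise let $\theta$ be the time of its $(Q+2)$-nd most recent notice. That notice and the following $Q$ have been handled completely, and they dequeued everything that was in the queue before them. So every edge now in the queue was decided at time $\theta$ or later.

Only the edges of the last $Q+1$ notices can have a base later than $\theta$. By Lemma~\ref{lem:span}, there are at most $Q$ others.
\end{proof}

Put $D_0=\lceil(2Q+1)/d\rceil=O(\log\log n)$.

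\paragraph{Splitting the root.}
The vertices on both sides are hubs. When an edge arrives, we send a notice to each endpoint, and then make a decision whose base is the current time. By Lemma~\ref{lem:hub}, the children have types $(D_0,\infty)$ and $(\infty,D_0)$. An arrival or a renewal causes at most five decisions.

\paragraph{Splitting a piece of type $(D,\infty)$.}
The right vertices are hubs. Each left vertex keeps all its edges of the piece in a list, which is either coarse, or fine with $K=1$. Let $\rho$ be the bound on the number of pins. The resets of the list are the arrivals.

When an edge arrives, we reset it. We send a notice about it, and about each edge that the list extends, to the respective hub. We then make a decision on the new edge, whose base is the current time.

At the end of every arrival or renewal, we repair the left side. While some left vertex $u$ has been given more than $(\rho+1)d$ edges, it hands one of them to a hub, as follows. For each pin, compute the label $\lambda$ that a decision with this base would now receive, and consider the at most $d$ edges that $u$ owns in $Y_\lambda$. Consider also the edges of the last $d$ resets at $u$. These \emph{excluded sets} have total size at most $(\rho+1)d$, so some edge $e$ given to $u$ lies in none of them. By Lemma~\ref{lem:list}, the interval of $e$ contains a pin. We make a decision on $e$ with that pin as its base, and this gives $e$ to its hub.

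The new base lies between the arrival of $e$ and the latest notice about $e$, so the rule for hubs is respected. The children therefore have types $(\rho+1,\infty)$ and $(D,D_0)$. Each decision gives at most one edge to the left side, so there are no more repairs than other decisions. If the list makes $c$ extensions per reset, then an arrival or a renewal causes $O(c)$ decisions.

\paragraph{Combining the splits.}
Split the piece of type $(D_0,\infty)$ with coarse lists. Its left child has type $(O(\log D_0),\infty)$. Split that child with fine lists, which leaves a left child of type $(2,\infty)$. Treat the piece of type $(\infty,D_0)$ symmetrically.

This makes five splits in all, and each list makes $O(\log D_0)$ extensions per reset. A decision causes at most one arrival in a child. So one update of the graph, which we pass to the root right after the push, causes $O(\log^2D_0)$ decisions in the five splits together. The same holds for one move. Thus (L2) holds with $F=O(\log^2D_0)$, and an update has $O(\sigma F^4)$ moves. We summarize.

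\begin{lemma}\label{lem:reduction}
The five splits partition the edges into a piece of type $(2,\infty)$, a piece of type $(\infty,2)$, and four pieces of type $(O(\log\log n),O(\log\log n))$. Every update causes $(\log^{(3)}n)^{O(1)}$ moves, decisions, and arrivals in these pieces.
\end{lemma}

\subsection{Agreeing on a Past Time}

A \emph{tuple} is a nondecreasing sequence of integers. Two tuples $a,a'$ with the same index set are \emph{$p$-close} if $a_i\le a'_{i+p}$ and $a'_i\le a_{i+p}$ whenever these entries exist.

\begin{lemma}\label{lem:agree}
There is a multiple $K=2^{O(\log^*n)}$ of $2048$ with the following property. Each tuple $a=(a_0,\dots,a_K)$ with entries in $[0,H]$ can be assigned a probability distribution $\pi_a$ on the integers in $[a_0,a_K]$, computable in $K^{O(1)}\log\log n$ time, so that for every nonempty family $\mathcal F$ of tuples,
\[
\sum_z\max_{a\in\mathcal F}\pi_a(z)\le
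\begin{cases}
3&\text{if $\mathcal F$ is pairwise $1$-close,}\\
O(\log^{(4)}n)&\text{if $\mathcal F$ is pairwise $(K/1024)$-close.}
\end{cases}
\]
\end{lemma}

\begin{proof}
Let $H_0=H$ and $H_{r+1}=\lfloor\log(H_r+1)\rfloor$. Let $r^*=\log^*n+O(1)$ be the least $r\ge5$ with $H_r\le1$. Put
\[
\mu=2r^*+1,\qquad k_r=2\mu\cdot4^{r^*-r},\qquad K=2k_0 .
\]
In this proof we center the indices. A tuple of \emph{depth} $r$ has indices $-k_r,\dots,k_r$ and entries in $[0,H_r]$. The tuples of the lemma have depth $0$.

For a tuple $a$ of depth $r<r^*$, write $k=k_r$, and define a tuple $\hat a$ of depth $r+1$ by
\[
\hat a_i=\big\lfloor\log\big(a_{k/2+i}-a_{-k/2-i}+1\big)\big\rfloor\qquad(|i|\le k/4).
\]
If $a$ and $a'$ are $p$-close, then so are $\hat a$ and $\hat a'$, because $[a_{-i},a_i]\subseteq[a'_{-i-p},a'_{i+p}]$.

For $0\le s\le\mu$, we define sets $Z_s(a)$ by downward induction on the depth. At every depth, $Z_s(a)$ consists of integers $z$ with
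\[
a_{-k+\mu-s}\le z\le a_{k-\mu+s}.
\]
At depth $r^*$ it contains all such integers. At a smaller depth it contains those for which some $j\in Z_s(\hat a)$ satisfies
\[
2^j\mid z\qquad\text{and}\qquad a_{-s}-2^j<z<a_s+2^j .
\]
These sets have three properties.

\emph{(i) $Z_0(a)$ is nonempty.} This is clear at depth $r^*$. Otherwise take $j\in Z_0(\hat a)$. Since $j\le\hat a_{k/4}$, the interval $[a_{-3k/4},a_{3k/4}]$ contains at least $2^j$ integers. Choose $2^j$ consecutive integers in it that include $a_0$. One of them is a multiple of $2^j$, and it lies in $Z_0(a)$ because $3k/4\le k-\mu$.

\emph{(ii) If $a,a'$ are $1$-close and $s<\mu$, then $Z_s(a)\subseteq Z_{s+1}(a')$.} This follows by induction, since raising $s$ by one relaxes each defining inequality by one index. Taking $a'=a$ shows that $Z_s(a)$ grows with $s$.

\emph{(iii) If a family of depth $0$ is pairwise $p$-close, and $p+\mu\le k_r$ for some $r\le r^*$, then the union of its sets $Z_\mu(a)$ has at most $4^r(H_r+1)$ elements.} After $r$ applications of $a\mapsto\hat a$, the corresponding union lies in $[0,H_r]$. So it suffices to show that, at each depth below $r$, a given $j$ produces at most four values $z$ over the whole family.

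Choose a member $a$ with $j\in Z_\mu(\hat a)$. Then $j\ge\hat a_{-k/4}$, so $J=[a_{-k/4},a_{k/4}]$ contains fewer than $2^{j+1}$ integers. Since $p+\mu\le k/4$, every member $a'$ has $a'_{-\mu},a'_\mu\in J$. Each $z$ produced by $j$ is therefore a multiple of $2^j$ at distance less than $2^j$ from $J$. There are at most four of these.

Now let $\omega_a(z)=2^{-s}$, where $s$ is least with $z\in Z_s(a)$, and let $\omega_a(z)=0$ if $z\notin Z_\mu(a)$. By (i), $W_a=\sum_z\omega_a(z)\ge1$. Define $\pi_a=\omega_a/W_a$. The second bound of the lemma follows from (iii) with $r=4$, since $K/1024=k_4/2$ and $\mu\le k_4/2$.

For the first bound, let $U$ be the union of the sets $Z_\mu(a)$ over $\mathcal F$. By (iii) with $r=r^*$, we have $|U|\le2\cdot4^{r^*}=2^\mu$. Choose $a'\in\mathcal F$ with $W_{a'}$ smallest. By (ii), $\omega_a(z)\le2\omega_{a'}(z)+2^{-\mu}$ for all $a\in\mathcal F$ and $z\in U$. Hence
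\[
\sum_z\max_{a\in\mathcal F}\pi_a(z)\le\frac{2W_{a'}+2^{-\mu}|U|}{W_{a'}}\le3 .
\]
Finally, each $j$ has at most four candidates $z$, so all the sets can be computed directly from their definition within the stated time.
\end{proof}

\subsection{Splitting Pieces of Bounded Degree}

Fix $K$ as in Lemma~\ref{lem:agree}, and consider a piece of finite type $(D_1,D_2)$. Each of its two sides is declared coarse or fine. Put $q=K/2048$ on a coarse side and $q=1$ on a fine side. For each $j\in\{0,q,2q,\dots,K-q\}$, a vertex keeps a list number $j$ that holds all its edges on that side. The lists of a coarse side are coarse. Those of a fine side are fine with parameter $K$.

Each edge $e$ carries a tuple $a(e)=(a_0(e),\dots,a_K(e))$ of times. An arrival of $e$ calls {\sf Touch}$(e,0)$, shown in Algorithm~\ref{alg:touch}. The scheduled resets are then executed one at a time until none remain. Whenever list $j$ of a vertex extends an edge $f$, we call {\sf Touch}$(f,j+q)$, with the value of $q$ for the side of that list.

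\begin{algorithm}[h]
\caption{{\sf Touch}$(e,i)$}\label{alg:touch}
\begin{algorithmic}[1]
\STATE set $a_i(e),\dots,a_K(e)$ to the current time
\STATE give $e$ to an endpoint $v$ with $\pi_{a(e)}\{z: v\text{ owns $e$ in }R_z\}\ge1/2$
\STATE at both endpoints, schedule a reset of $e$ in every list numbered $j\ge i$
\end{algorithmic}
\end{algorithm}

Every $z$ in the support of $\pi_{a(e)}$ lies between the arrival of $e$ and the present. Thus $e\in G_z$, and line~2 is well defined. It is evaluated exactly, so no randomness is involved.

\paragraph{Correctness and Runtime Analysis}

\begin{lemma}\label{lem:sync}
On a fine side, each vertex is given at most $7d$ edges. On a coarse side with degree bound $Dd$, each vertex is given at most $(\log D)^{O(1)}\cdot O(d\log^{(4)}n)$ edges.
\end{lemma}

\begin{proof}
Fix a vertex $v$ on that side, at a moment when no reset is pending. The interval of an edge $e$ in list $j$ is contained in $[a_j(e),a_{j+q}(e)]$. By Lemma~\ref{lem:list}, the number of edges that are unpinned in some list of $v$ is at most $K(\lceil d/K\rceil-1)\le d$ on a fine side, and at most $2048d$ on a coarse side.

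Group the other edges into classes, according to a choice of a pin $z_j$ in their interval for each list $j$. There is one class on a fine side, and there are $O(\log D)^{2048}$ classes on a coarse side. Let $e,e'$ be in the same class. For $i\le K-2q+1$ and $j=q\lceil i/q\rceil$, we have
\[
a_i(e)\le a_j(e)\le z_j\le a_{j+q}(e')\le a_{i+2q-1}(e').
\]
So the tuples of a class are pairwise $(2q-1)$-close. The number of edges of a class $C$ that are given to $v$ is at most
\[
2\sum_{e\in C}\ \sum_{z:\ v\text{ owns $e$ in }R_z}\pi_{a(e)}(z)
\ \le\ 2d\sum_z\max_{e\in C}\pi_{a(e)}(z).
\]
By Lemma~\ref{lem:agree}, this is at most $6d$ on a fine side and $O(d\log^{(4)}n)$ on a coarse side.
\end{proof}

\begin{lemma}\label{lem:touches}
An arrival causes at most $T_1T_2$ touches, where $T_i=O(\log D_i)^{2048}$ if side $i$ is coarse, and $T_i=(1+D_iK)^K$ if it is fine.
\end{lemma}

\begin{proof}
Each touch is reached from the first one by a chain of extensions. Along a chain the list numbers strictly increase, because an extension by list $j$ schedules resets only in lists numbered at least $j+q$. So a chain is determined by stating, for each side and each list number of that side, whether the chain uses it and, if so, which extension it follows. A side with $c$ extensions per reset contributes a factor of at most $(1+c)^{K/q}$. Lemma~\ref{lem:list} now gives the bound.
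\end{proof}

\subsection{Conclusion}

\begin{theorem}\label{thm:main}
Let a simple graph on $n$ vertices start empty and undergo edge insertions and deletions, with arboricity always at most a given $\alpha$. A deterministic algorithm maintains an explicit orientation with the following guarantees.
\begin{itemize}[noitemsep]
\item After every update, all out-degrees are $O(\alpha)$.
\item Every update flips $(\log\log\log n)^{O(1)}$ edges.
\item Every update takes $O\big((1+\log\alpha/\log\log n)^2\log n\big)$ time. This is $O(\log n)$ for $\alpha\le(\log n)^{O(1)}$, and $O(\alpha+\log n)$ for all $\alpha$.
\end{itemize}
\end{theorem}

\begin{proof}
\emph{Out-degree.} Start from the six pieces of Lemma~\ref{lem:reduction}. Two of them are already leaves. In the other four, both sides begin at stage $0$ of the following table.
\begin{center}
\begin{tabular}{lcccc}
\hline
Stage & 0 & 1 & 2 & 3\\
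Value of $D$ & $O(\log^{(2)}n)$ & $(\log^{(3)}n)^{O(1)}$ & $(\log^{(4)}n)^{O(1)}$ & $7$\\
Mode & coarse & coarse & fine & \\
\hline
\end{tabular}
\end{center}
Split every piece that has no side at stage $3$, using the modes in the table. By Lemma~\ref{lem:sync}, the left side advances one stage in the left child, and the right side advances one stage in the right child. In each child the other side keeps its stage. So after at most five splits along any branch, some side is at stage $3$. The tree has $O(1)$ leaves, and each contributes at most $7d$ to the out-degree of a vertex.

\emph{Flips.} In Lemma~\ref{lem:touches}, a coarse side contributes a factor $(\log^{(3)}n)^{O(1)}$. For large $n$ we have $K\le\log^{(5)}n$, so a fine side contributes at most
\[
2^{O((\log^{(5)}n)^2)}\le2^{\log^{(4)}n}=\log^{(3)}n .
\]
A touch causes at most one arrival in a child, and departures cause no touches. The tree has constant depth, so by Lemma~\ref{lem:reduction} an update causes $(\log^{(3)}n)^{O(1)}$ touches and arrivals in all. An edge can be flipped only when it arrives in a leaf.

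\emph{Time.} The algorithm of Theorem~\ref{thm:implicit} takes $O(\eta\log n)$ time. A decision needs binary searches among the levels and at most one query to that algorithm. A touch needs the distribution of Lemma~\ref{lem:agree} and $K^{O(1)}$ queries.

It remains to implement the repair of Section~\ref{sec:hubs}. There we must find an element of the set $A$ of edges given to $u$ that lies in no excluded set, knowing that $|A|$ exceeds the total size of these sets. Keep $A$, the edges of the last $d$ resets, and the edges that $u$ owns in the part of each $Y_\lambda$ copied from $\cA$ in balanced search trees, ordered by name and storing subtree sizes. The edges that $u$ owns in $R_{o_\lambda}$ can be counted by Theorem~\ref{thm:implicit}. Some of the counted edges may have been deleted since, but each excluded set still has size at most $d$.

Cut the range of names at the median of $A$. In at least one of the two parts, $A$ still outnumbers the excluded sets together. Continue in that part. After $O(\log|A|)$ rounds, the range contains one element of $A$ and no excluded element. Since $\log\alpha\le\eta\log\log n$, the search takes $\eta^2(\log\log n)^{O(1)}$ time.

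The same bound covers every other move, decision and touch. An update therefore takes $O(\eta\log n)+\eta^2(\log\log n)^{O(1)}=O(\eta^2\log n)$ time. For $\alpha\le(\log n)^{O(1)}$ we have $\eta=O(1)$. For $\alpha>\log^2n$, both $\eta^2$ and $\log n$ are $O(\sqrt\alpha)$, so the time is $O(\alpha)$.
\end{proof}

\noindent{\bf Remark:}
The theorem does not reach $2^{O(\log^*n)}$ flips, which would match the lower bound of~\cite{DG26} up to the constant in the exponent. Our bound is governed by the degree $O(\alpha\log\log n)$ in Lemma~\ref{lem:reduction}, which comes from the logarithmic height of the ladder. We also do not know whether out-degree $O(\alpha)$ is possible in $o(\log n)$ worst-case time for constant $\alpha$.

{\small
\begin{thebibliography}{DENS26}

\bibitem[AT07]{AT07}
A.~Andersson and M.~Thorup.
Dynamic ordered sets with exponential search trees.
{\em J. ACM}, 54(3):13, 2007.

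\bibitem[BB20]{BB20}
E.~Berglin and G.~S. Brodal.
A simple greedy algorithm for dynamic graph orientation.
{\em Algorithmica}, 82, 2020.

\bibitem[BBD+26]{BBD26}
G.~Blelloch, A.~Brady, L.~Dhulipala, J.~Fineman, K.~Gowda, and C.~Hutton.
Faster parallel batch-dynamic algorithms for low out-degree orientation.
arXiv:2602.17811, 2026.

\bibitem[BF99]{BF99}
G.~S. Brodal and R.~Fagerberg.
Dynamic representations of sparse graphs.
In {\em WADS}, pages 342--351, 1999.

\bibitem[BKK+21]{BKK21}
M.~A. Bender, T.~Kopelowitz, W.~Kuszmaul, E.~Porat, and C.~Stein.
Incremental edge orientation in forests.
In {\em ESA}, pages 12:1--12:18, 2021.

\bibitem[BNS13]{BNS13}
A.~Beimel, K.~Nissim, and U.~Stemmer.
Private learning and sanitization: Pure vs.\ approximate differential privacy.
In {\em APPROX-RANDOM}, 2013. arXiv:1407.2674.

\bibitem[BS80]{BS80}
J.~L. Bentley and J.~B. Saxe.
Decomposable searching problems I: Static-to-dynamic transformation.
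{\em J. Algorithms}, 1(4):301--358, 1980.

\bibitem[CCH+24]{CCH24}
C.~Chekuri, A.~B. Christiansen, J.~Holm, I.~van~der Hoog, K.~Quanrud, E.~Rotenberg, and C.~Schwiegelshohn.
Adaptive out-orientations with applications.
In {\em SODA}, 2024. arXiv:2310.18146.

\bibitem[CLN+23]{CLN23}
E.~Cohen, X.~Lyu, J.~Nelson, T.~Sarl\'os, and U.~Stemmer.
Optimal differentially private learning of thresholds and quasi-concave optimization.
In {\em STOC}, 2023. arXiv:2211.06387.

\bibitem[DENS26]{DENS26}
G.~M. Domingues, D.~Erman, M.~H. Nguyen, and S.~Solomon.
Dynamic edge orientation in iterated logarithmic time.
arXiv:2612.13679, 2026.

\bibitem[DG26]{DG26}
L.~Dhulipala and K.~N. Gowda.
Superconstant recourse lower bounds for dynamic edge orientation.
arXiv:2612.27990, 2026.

\bibitem[Dhu26]{Dhu26}
L.~Dhulipala.
Dynamic graph orientation in $O(\log\log n)$ amortized time.
arXiv:2612.09982, 2026.

\bibitem[DNS26]{DNS26}
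G.~M. Domingues, M.~H. Nguyen, and S.~Solomon.
Dynamic edge orientation via random walks: From trees to outerplanar graphs and beyond.
arXiv:2608.24776, 2026.

\bibitem[DSST89]{DSST89}
J.~R. Driscoll, N.~Sarnak, D.~D. Sleator, and R.~E. Tarjan.
Making data structures persistent.
{\em J. Comput. Syst. Sci.}, 38(1):86--124, 1989.

\bibitem[HW26]{HW26}
S.~Hiken and N.~Wein.
Dynamic edge orientation on low-arboricity graphs: Breaking the $\log n$ barrier.
arXiv:2611.10161, 2026.

\bibitem[KKPS14]{KKPS14}
T.~Kopelowitz, R.~Krauthgamer, E.~Porat, and S.~Solomon.
Orienting fully dynamic graphs with worst-case time bounds.
In {\em ICALP}, 2014. arXiv:1312.1382.

\bibitem[NW64]{NW64}
C.~St.~J.~A. Nash-Williams.
Decomposition of finite graphs into forests.
{\em J. London Math. Soc.}, 39(1):12, 1964.

\bibitem[PT14]{PT14}
M.~P\u{a}tra\c{s}cu and M.~Thorup.
Dynamic integer sets with optimal rank, select, and predecessor search.
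In {\em FOCS}, 2014.

\bibitem[SW20]{SW20}
S.~Sawlani and J.~Wang.
Near-optimal fully dynamic densest subgraph.
In {\em STOC}, 2020.

\end{thebibliography}
}

\end{document}
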